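# Elliptic systems with a monotone nonlinearity: optimal regularity of the gradient

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a scalar equation $-\Delta u+A(u)\ni f$ with $A$ monotone, $f\in L^q$ implies $u\in W^{2,q}_{\rm loc}$. For systems, the classical argument works only for $q=2$ and does not decide whether the gradient is continuous. We show that, for any number of variables and components, solutions with bounded right-hand side are of class $C^{1,1/2}$, with an estimate that is independent of $A$. An example with two components shows that the exponent $1/2$ is optimal and that $W^{2,q}$-regularity fails for every $q>2$. We also treat Hilbert space valued solutions, Neumann boundary conditions, and phase-field systems with arbitrary convex potentials.

## 1 Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded domain and let $\Phi:\mathbb R^N\to(-\infty,\infty]$ be proper, convex and lower semicontinuous. The system

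$$-\Delta u+\partial\Phi(u)\ni f\quad\text{in }\Omega \tag{1.1}$$

is the optimality condition for the energy

$$E(u)=\int_\Omega \tfrac12|Du|^2+\Phi(u)-f\cdot u\;dx. \tag{1.2}$$

In applications, $\Phi$ is often singular. Examples are the indicator function of the Gibbs simplex, the mixing entropy of a multi-component alloy [7], and the Ball–Majumdar potential for liquid crystals [1]. The parabolic version of (1.1) is associated with backward stochastic variational inequalities [11]. More generally, $\partial\Phi$ may be replaced by any monotone graph $A$.

For $N=1$, the regularity theory goes back to Brezis and Stampacchia [4] and Brezis and Strauss [5]. One tests the equation with $|\xi|^{q-2}\xi$, where $\xi\in A(u)$. This bounds $\xi$ in $L^q$, and linear theory gives $u\in W^{2,q}_{\rm loc}$.

For $N\ge2$, this test function need not depend monotonically on $u$ unless $q=2$. What remains is the $H^2$-estimate, which for $d=1$ and Hilbert space valued solutions appears in the work of Barbu [2] and Brezis [3]. It implies continuity of $Du$ only if $d=1$. More can be said for special potentials, for instance for indicator functions of smooth sets [9]. For singular convex potentials and more general gradient energies, Evans, Kneuss and Tran [8] proved partial regularity. To our knowledge, it has remained open whether solutions of (1.1) are always continuously differentiable, and whether the scalar $W^{2,q}$-theory for $q>2$ extends to systems.

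We answer both questions. If $f\in L^q$ with $q>2d$, then

$$\|Du\|_{C^{0,1/2}(\overline V)}\le C\big(\|Du\|_{L^2(\Omega)}+\|f\|_{L^q(\Omega)}\big)\qquad\text{for }V\Subset\Omega,$$

with a constant that does not depend on $A$. Even for $f=0$ and $N=2$, solutions need not belong to $C^{1,\gamma}$ for any $\gamma>1/2$, or to $W^{2,q}$ for any $q>2$.

The main difficulty is that the problem is not invariant under the subtraction of affine functions, so the usual excess decay arguments do not apply. We combine difference quotients with a singular matrix weight that is positive and divergence-free, and therefore does not see affine functions. Weighted second-order estimates by spherical harmonics go back to Cordes [6], and divergence-free positive tensors were studied by Serre [12] for other purposes. This first step yields a Hölder exponent between $1/4$ and $1/2$.

To reach $1/2$, we apply the monotonicity of $A$ to pairs of points at very different distances from a given center. It turns out that the contributions of $\Delta u$ at well-separated scales point in different directions of $\mathbb R^N$. Hence only a few scales can contribute.

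Section 2 contains the assumptions and the main results. The weighted estimates are derived in Section 3, and the optimal exponent is obtained in Section 4. Section 5 presents the counterexample. Minimizers, boundary regularity and evolution problems are treated in Section 6.

## 2 Preliminaries and main results

### 2.1 Notation

We write $B_r$ for the open ball of radius $r$ centered at $0$, and $\langle w\rangle_U$ for the mean of $w$ over $U$. For $x\neq0$ we set $\omega=x/|x|$. Inner products are denoted by a dot. For a $d\times d$ matrix $W$, we put $W:D^2u=\sum_{i,j}W_{ij}\partial_i\partial_ju$.

We fix a radial, radially nonincreasing function $\eta\in C_c^\infty(B_1)$ with $\eta=1$ on $B_{1/2}$, and we set $\eta_R=\eta(\cdot/R)$.

### 2.2 General assumptions

**(A1)** $\Omega\subset\mathbb R^d$ is a bounded domain with $d\ge2$, and $X$ is a real separable Hilbert space.

**(A2)** The graph $A\subset X\times X$ is monotone, i.e., $(\xi-\xi')\cdot(z-z')\ge0$ whenever $\xi\in A(z)$ and $\xi'\in A(z')$.

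**(A3)** The operator $L=a:D^2+\sum_ib_i\partial_i$ has real scalar coefficients. For some $K\ge1$, the matrix field $a$ is symmetric and $K$-Lipschitz with $K^{-1}I\le a\le KI$, and $b$ is measurable with $|b|\le K$.

**(A4)** $f\in L^q(\Omega;X)$ for some $q\in(d,\infty]$.

**Definition 2.1.** A *solution* of

$$-Lu+A(u)\ni f\quad\text{in }\Omega \tag{2.1}$$

is a function $u\in H^1(\Omega;X)\cap H^2_{\rm loc}(\Omega;X)$ such that $\xi:=Lu+f$ satisfies $\xi\in A(u)$ almost everywhere.

### 2.3 Regularity in the interior

Our main result concerns finitely many components.

**Theorem 2.2.** *Assume (A1)–(A4) with $X=\mathbb R^N$, and let $0<\gamma\le\frac12$ satisfy $\gamma<1-\frac dq$. Then every solution of (2.1) belongs to $C^{1,\gamma}_{\rm loc}(\Omega;X)$. For every open set $V\Subset\Omega$,*

$$\|Du\|_{C^{0,\gamma}(\overline V)}\le C\big(\|Du\|_{L^2(\Omega)}+\|f\|_{L^q(\Omega)}\big), \tag{2.2}$$

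*where $C$ depends only on $d,N,K,q,\gamma,V$ and $\Omega$.*

The proof is given in Section 4. It builds on the following estimate, which is proved in Section 3 and does not depend on the number of components. Set

$$\alpha_d:=\frac{d+1}{2d+\sqrt{3d^2+1}}\in\Big(\frac14,\frac12\Big).$$

This is the smaller root of $(d-1)\alpha^2-4d\alpha+d+1$.

**Theorem 2.3.** *Assume (A1)–(A4), and let $0<\gamma<\min\{\alpha_d,1-\frac dq\}$. Then every solution of (2.1) satisfies (2.2) with a constant depending only on $d,K,q,\gamma,V$ and $\Omega$.*

For infinite-dimensional $X$, we do not determine the optimal exponent.

### 2.4 Optimality

**Theorem 2.4.** *There are a proper, convex, lower semicontinuous function $\Phi$ on $\mathbb R^2$, an open interval $J\ni0$ and $U\in H^2(J;\mathbb R^2)$ such that $U''\in\partial\Phi(U)$ a.e. in $J$, and such that $U$ is not of class $C^{1,\gamma}$ near $0$ for any $\gamma>\frac12$.*

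*Consequently, in every dimension, $u(x)=U(x_1)$ solves (1.1) with $f=0$ in $J^d$. It belongs neither to $C^{1,\gamma}_{\rm loc}$ for $\gamma>\frac12$ nor to $W^{2,q}_{\rm loc}$ for $q>2$.*

The example is constructed in Section 5.

### 2.5 Minimizers, boundary regularity and phase-field systems

In this subsection $X=\mathbb R^N$. The proofs can be found in Section 6.

**Corollary 2.5.** *Let $f$ and $\gamma$ be as in Theorem 2.2.*

*(a) If $u\in H^1(\Omega;\mathbb R^N)$ has finite energy (1.2) and minimizes $E$ on $u+H^1_0(\Omega;\mathbb R^N)$, then (2.2) holds with a constant independent of $\Phi$.*

*(b) If $\Omega$ is of class $C^3$ and $u\in H^2(\Omega;\mathbb R^N)$ solves (2.1) with $L=\Delta$ and $\partial_{\mathbf n}u=0$ on $\partial\Omega$, then (2.2) holds with $V=\Omega$.*

**Corollary 2.6.** *Let $\Omega$ be of class $C^3$, let $A$ satisfy (A2), let $G:\mathbb R^N\to\mathbb R^N$ be Lipschitz, and let $0<t_0<T$. Impose homogeneous Neumann conditions on $u$ and $\mu$ below.*

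*(a) If $u\in H^1(0,T;L^2)\cap L^2(0,T;H^2)$ solves the Allen–Cahn system*

$$\partial_tu-\Delta u+A(u)\ni G(u),$$

*then $u\in L^\infty(t_0,T;C^{1,1/2}(\overline\Omega))$.*

*(b) Let $d\in\{2,3\}$. If $u\in H^1(0,T;(H^1)')\cap L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$ and $\mu\in L^2(0,T;H^1)$ form a weak solution of the Cahn–Hilliard system*

$$\partial_tu=\Delta\mu,\qquad \mu\in-\Delta u+A(u)-G(u),$$

*then $u\in L^\infty(t_0,T;C^{1,\gamma}(\overline\Omega))$ for $\gamma=\frac12$ if $d=2$, and for all $\gamma<\frac12$ if $d=3$.*

## 3 Weighted estimates and Hölder continuity of the gradient

All constants in this section are independent of $X$ and $A$.

### 3.1 A positive measure associated with a solution

For a solution $u$, define $\beta\in L^1_{\rm loc}(\Omega;\mathbb R^d)$ and a matrix $S$ of distributions by

$$\beta_i:=\xi\cdot\partial_iu,\qquad S_{ij}:=\tfrac12(\partial_i\beta_j+\partial_j\beta_i)-\xi\cdot\partial_i\partial_ju .$$

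**Lemma 3.1.** *$S$ is a Radon measure with values in the positive semidefinite matrices. For every symmetric $W\in C_c^\infty(\Omega;\mathbb R^{d\times d})$,*

$$\int W:dS+\int\xi\cdot(W:D^2u)\,dx=-\int\beta\cdot\operatorname{div}W\,dx. \tag{3.1}$$

**Proof.** Let $e\in\mathbb R^d$, let $0\le\phi\in C_c^\infty(\Omega)$, and write $\delta_hw=(w(\cdot+he)-w)/h$. By (A2),

$$0\le\int\phi\,\delta_h\xi\cdot\delta_hu\,dx=-\int\xi\cdot\delta_{-h}(\phi\,\delta_hu)\,dx .$$

As $h\to0$, the right-hand side tends to $-\int\xi\cdot\partial_e(\phi\,\partial_eu)\,dx$, which is the action of $e\cdot Se$ on $\phi$. Hence $e\cdot Se$ is a nonnegative measure for every $e$, and polarization gives the first claim. Identity (3.1) is the definition of $S$. ∎

From now on, we work with the nonnegative measure

$$m:=\operatorname{tr}S+|D^2u|^2\,dx .$$

### 3.2 A divergence-free weight

For $0<\alpha\le\frac12$, we set

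$$s:=d-2+2\alpha,\qquad \vartheta:=\frac{1-2\alpha}{d-1},\qquad W_\alpha:=|x|^{-s}\big(\vartheta I+(1-\vartheta)\,\omega\otimes\omega\big).$$

Then $W_\alpha\ge\vartheta|x|^{-s}I$. Since $(d-1)(1-\vartheta)=s$, we have $\operatorname{div}W_\alpha=0$ away from the origin. Thus, for smooth radial $\chi$,

$$\operatorname{div}(\chi W_\alpha)=|x|^{-s}\chi'(|x|)\,\omega\qquad\text{for }x\ne0. \tag{3.2}$$

**Lemma 3.2.** *Let $w\in H^2(\mathbb R^d;X)$ have compact support.*

*(a) If $\alpha<\alpha_d$ and $\int|x|^{-s}|D^2w|^2dx<\infty$, then, for some $c=c(d,\alpha)>0$,*

$$\int\Delta w\cdot(W_\alpha:D^2w)\,dx\ge c\int|x|^{-s}|D^2w|^2\,dx .$$

*(b) If $w$ vanishes near $0$, then*

$$\int\Delta w\cdot(W_{1/2}:D^2w)\,dx\ge-\frac34\int|x|^{-d-1}|Dw|^2\,dx .$$

**Proof.** We may assume that $w$ is scalar. It also suffices to consider $w\in C_c^\infty(\mathbb R^d\setminus\{0\})$. For (b) this is clear.

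For (a), we first mollify $w$, which is permitted because $|x|^{-s}$ is an $A_2$-weight. We then subtract the first-order Taylor polynomial at $0$, which changes neither side, and multiply by $\eta_R-\eta_\rho$. The squared weighted norm of the resulting error in $D^2w$ is $O(\rho^{d-s}+R^{d-2-s})$. It tends to zero as $\rho\to0$ and $R\to\infty$.

Write $w=|x|^{1+\alpha}h(\log|x|,\omega)$. We apply the Fourier transform in the first variable of $h$, with frequency $\tau$, and expand in spherical harmonics, with eigenvalues $\lambda=l(l+d-2)$. With $z=1+\alpha+i\tau$, the operators $|x|^2\Delta$ and $|x|^{s+2}W_\alpha:D^2$ act as multiplication by

$$z(z+d-2)-\lambda\qquad\text{and}\qquad z(z-2\alpha)-\vartheta\lambda .$$

By Plancherel's theorem, the left-hand side of (a) and (b) is a quadratic form in $h$ with symbol

$$\tau^4+(2d+4\alpha-P-Q)\,\tau^2+PQ, \tag{3.3}$$

where

$$P=(1+\alpha)(d-1+\alpha)-\lambda,\qquad Q=1-\alpha^2-\vartheta\lambda .$$

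Since $P+Q\le(1+\alpha)d-\lambda$, the coefficient of $\tau^2$ is positive.

Let $\alpha<\alpha_d$. There are three cases.

- For $l=0$, both $P$ and $Q$ are positive.
- For $l=1$, we have $P=\alpha(d+\alpha)>0$ and $Q=\alpha(2-\alpha)>0$.
- For $l\ge2$, we have $\lambda\ge2d$. Hence $P<0$ and $(d-1)Q\le-\big((d-1)\alpha^2-4d\alpha+d+1\big)<0$.

As $\vartheta>0$, the symbol (3.3) is therefore at least $c(1+\tau^2+\lambda)^2$. The form thus controls the squared $H^2$-norm of $h$ on $\mathbb R\times\mathbb S^{d-1}$, which proves (a).

For $\alpha=\frac12$ we have $Q=\frac34$, so (3.3) is at least $-\frac34\lambda$. This proves (b). ∎

### 3.3 The decay estimate

Let $V\Subset\Omega$ and $x_0\in V$. We substitute $x_0+\rho\,a(x_0)^{1/2}x$ for $x$ and multiply $\xi$ and $f$ by $\rho^2$. This preserves (A2). Given $\varepsilon>0$, we can choose $\rho$, uniformly in $x_0$, such that in the new variables

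$$\xi=\Delta u+g,\qquad |g|\le|f|+\varepsilon|Du|+\varepsilon|x||D^2u|\qquad\text{in }B_2 . \tag{3.4}$$

The symmetric gradient $\mathcal E$ of $\beta$ is a measure, and

$$|\mathcal E|+|\operatorname{div}\beta|\le C\,(m+|g|^2dx). \tag{3.5}$$

For nonnegative $\psi\in C_c^\infty(B_2)$ and $w\in H^2(B_2;X)$, integration by parts gives

$$\int\psi|D^2w|^2dx\le\int\psi|\Delta w|^2dx+C\int|D\psi||Dw||D^2w|\,dx. \tag{3.6}$$

We use (3.1) with $W=\eta_2^2I$, together with (3.6) and Young's inequality. For small $\varepsilon$, this yields

$$m(B_1)\le C\big(\|Du\|_{L^2(B_2)}^2+\|f\|_{L^2(B_2)}^2\big). \tag{3.7}$$

We call the center $x_0$ *admissible* if $\int_{B_1}|x|^{-s}dm<\infty$. The measures $m$ in the old and the new variables are comparable, and $s<d$. By Fubini's theorem, almost every center is therefore admissible.

**Proposition 3.3.** *Let $\alpha<\alpha_d$ and let the center be admissible. Then, for $0<R\le1$,*

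$$\int_{B_R}|x|^{-s}dm\le CR^{-s}m(B_R)+C\int_{B_R}|x|^{-s}|g|^2dx, \tag{3.8}$$

*where $C=C(d,\alpha)$.*

**Proof.** We may assume that the last integral is finite. For $\rho<R/2$, we use (3.1) with $W=\eta_R^2(1-\eta_\rho)W_\alpha$. By (3.2), $\operatorname{div}W=\nabla\psi$ for a radial $\psi\in C_c^\infty(B_R)$ with

$$|\psi|\le CR^{-s}+C\rho^{-s}\mathbf 1_{B_\rho}.$$

The right-hand side of (3.1) thus equals $\int\psi\,d(\operatorname{div}\beta)$. By (3.5) and admissibility, $\rho^{-s}|\operatorname{div}\beta|(B_\rho)\to0$ as $\rho\to0$. Consequently,

$$\vartheta\int\eta_R^2|x|^{-s}\,d\operatorname{tr}S+\int\eta_R^2(\Delta u+g)\cdot(W_\alpha:D^2u)\,dx\le CR^{-s}\Big(m(B_R)+\int_{B_R}|g|^2dx\Big).$$

Let $\ell$ be the affine function for which $u-\ell$ and its gradient have mean zero in $B_R$, and set $w=\eta_R(u-\ell)$. The difference $D^2w-\eta_RD^2u$ vanishes in $B_{R/2}$. By Poincaré's inequality, its squared $L^2$-norm is at most $Cm(B_R)$.

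Lemma 3.2(a) and Young's inequality now bound the integral over $B_{R/2}$ in (3.8). The integral over the remaining annulus is at most $CR^{-s}m(B_R)$. ∎

**Proof of Theorem 2.3.** Take $\alpha=\gamma$ and an admissible center. Since $\alpha<1-d/q$, Hölder's inequality gives

$$\int_{B_R}|x|^{-s}|f|^2dx\le CR^{d-s-2d/q}\,\|f\|_{L^q}^2. \tag{3.9}$$

By Hardy's inequality,

$$\int_{B_1}|x|^{-s}|Du|^2dx\le C\int_{B_1}|Du|^2+|x|^{2-s}|D^2u|^2\,dx .$$

We insert (3.4) into (3.8) with $R=1$. For small $\varepsilon$, the terms containing $D^2u$ can be absorbed, as they are finite. Using (3.7) and returning to the original variables, we obtain

$$\int_{B_r(x_0)}|D^2u|^2dx\le Cr^{d-2+2\gamma}\big(\|Du\|_{L^2(\Omega)}+\|f\|_{L^q(\Omega)}\big)^2 \tag{3.10}$$

for all $r$ below a fixed radius. This holds for almost all $x_0\in V$, and by continuity for all $x_0\in V$. Since $V\Subset\Omega$ is arbitrary, Morrey's Dirichlet growth theorem implies (2.2). ∎

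## 4 The optimal Hölder exponent

This section is devoted to Theorem 2.2. The finite dimension of $X$ enters through an elementary counting argument.

**Lemma 4.1.** *Let $C_0,\nu>0$, $0<\delta\le1$ and $\mathcal J\subset\mathbb N_0$. Suppose that vectors $z_j\in\mathbb R^N$, $j\in\mathcal J$, satisfy $|z_j|\ge\delta$ and*

$$z_i\cdot z_j\le C_02^{-\nu(j-i)}+\tfrac14\delta^2\qquad\text{for all } i<j \text{ in }\mathcal J.$$

*Then $\#\mathcal J\le C\log(2/\delta)$, where $C=C(N,C_0,\nu)$.*

**Proof.** Choose a positive integer $n\le C\log(2/\delta)$ with $C_02^{-\nu n}\le\delta^2/4$. If $i\ne j$ are congruent modulo $n$, the unit vectors $z_i/|z_i|$ and $z_j/|z_j|$ have distance at least $1$. By volume comparison, each residue class therefore contains at most $3^N$ elements of $\mathcal J$. ∎

**Proof of Theorem 2.2.** We proceed in five steps.

*Step 1: Rescaled solutions.* By Theorem 2.3, $Du$ is continuous and locally bounded by the right-hand side of (2.2). After shrinking $\Omega$, we may include the first-order terms of $L$ in $f$. Dividing $u$, $\xi$ and $f$ by a constant, we may also assume $\|Du\|_{L^2}+\|f\|_{L^q}\le1$.

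Fix $\alpha=\min\{\gamma,\frac14\}$ and an admissible center, and use the variables of Section 3.3. The term $\varepsilon|Du|$ is now absent from (3.4). Put $r_j=2^{-j}$ and

$$M_j:=\max_{0\le i\le j}\max\big\{r_i^{2\gamma-1},\;r_i^{1-d}m(B_{r_i})\big\}.$$

It suffices to prove

$$M_j\le Cr_j^{2\gamma-1}, \tag{4.1}$$

since this gives (3.10) and hence (2.2).

For small $\varepsilon$, the estimates (3.8) and (3.9) yield

$$r^{1-d}m(B_r)\le C(R/r)^{1-2\alpha}\big(R^{1-d}m(B_R)+R^{1-2d/q}\big)\qquad\text{for } r\le R\le1.$$

Because $\alpha\le\gamma<1-d/q$, it follows that

$$M_j\le M_{j+n}\le C2^{(1-2\alpha)n}M_j .$$

Let $v=u-u(0)-Du(0)x$. On $B_1$, we define

$$v_j(x):=r_j^{-3/2}M_j^{-1/2}v(r_jx),\qquad g_j(x):=r_j^{1/2}M_j^{-1/2}g(r_jx).$$

With $\nu:=\min\{\frac\alpha2,\,1-\frac dq-\gamma\}>0$, we have

$$\|D^2v_j\|_{L^2(B_1)}\le1,\qquad\|g_j\|_{L^2(B_1)}\le C2^{-\nu j}. \tag{4.2}$$

The functions $v_j$ are related by

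$$v_j(2^{-n}x)=2^{-n}\kappa_{j,n}\,v_{j+n}(x),\qquad 2^{-n/2}\le\kappa_{j,n}:=\Big(\frac{M_{j+n}}{2^nM_j}\Big)^{1/2}\le C2^{-\alpha n}. \tag{4.3}$$

We measure their size by

$$O_j:=\|Dv_j-\langle Dv_j\rangle_{B_1}\|_{L^2(B_1)},\qquad Y_j:=\|v_j\|_{H^1(B_1)} .$$

Poincaré's inequality gives $O_j\le C$. Since $v_j\in C^1$ vanishes at $0$ together with its gradient, we can telescope the means over the balls $B_{2^{-n}}$. By (4.3),

$$|\langle Dv_j\rangle_{B_1}|\le C\sum_{n\ge0}\kappa_{j,n}O_{j+n},\qquad|\langle v_j\rangle_{B_1}|\le C\sum_{n\ge0}2^{-n}\kappa_{j,n}\|Dv_{j+n}\|_{L^2(B_1)} .$$

Therefore

$$Y_j\le C\sum_{n\ge0}2^{-\alpha n}O_{j+n}\le C. \tag{4.4}$$

*Step 2: Interaction of different scales.* We claim that, for $j>i$,

$$\int_{B_1}\int_{B_1}\big(\Delta v_j(x)\cdot v_i(y)\big)_+\,dx\,dy\le C2^{-\nu(j-i)}. \tag{4.5}$$

Let $T(x,y)=v(y)-v(x)-Dv(x)(y-x)$, which is also the Taylor remainder of $u$. The inequality $(\xi(x)-\xi(y))\cdot(u(x)-u(y))\ge0$ can be written as

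$$\xi(x)\cdot T(x,y)+\xi(y)\cdot T(y,x)\le(\beta(y)-\beta(x))\cdot(y-x).$$

For almost all $x\in B_{r_j}$ and $y\in B_{r_i}$, this gives

$$\big(\xi(x)\cdot v(y)\big)_+\le|(\beta(y)-\beta(x))\cdot(y-x)|+|\xi(x)|\big(|v(x)|+2r_i|Dv(x)|\big)+|\xi(y)||T(y,x)|. \tag{4.6}$$

By (4.2) and (4.4), the means of $r_k|\xi|^2$, $r_k^{-1}|Dv|^2$ and $r_k^{-3}|v|^2$ over $B_{r_k}$ are at most $CM_k$. Hence the last two terms in (4.6) have mean at most $Cr_iM_j$ over $B_{r_j}\times B_{r_i}$.

To estimate the first term, suppose for the moment that $\beta$ is smooth. Then

$$|(\beta(y)-\beta(x))\cdot(y-x)|\le4r_i^2\int_0^1|\mathcal E|\big((1-t)x+ty\big)\,dt .$$

Put $\rho_t=(1-t)r_j+tr_i$. If $(x,y)$ is uniformly distributed in $B_{r_j}\times B_{r_i}$, the point $(1-t)x+ty$ lies in $B_{\rho_t}$ and has density at most $C\rho_t^{-d}$. The mean of the first term is thus at most

$$Cr_i^2\int_0^1\rho_t^{-d}\,|\mathcal E|(\overline{B_{\rho_t}})\,dt .$$

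By mollification, this bound also holds for our $\beta$. In view of (3.5) and (4.2), it does not exceed

$$Cr_i^2M_j\int_0^1\rho_t^{-1}dt\le C(j-i)\,r_iM_j .$$

We now multiply the mean of (4.6) by $r_j^{1/2}r_i^{-3/2}(M_iM_j)^{-1/2}$ and obtain

$$\int_{B_1}\int_{B_1}\big((\Delta v_j+g_j)(x)\cdot v_i(y)\big)_+dx\,dy\le C(j-i)\,\kappa_{i,j-i}.$$

Together with (4.2)–(4.4), this proves (4.5).

*Step 3: The means are small at most scales.* Let $p_j:=\langle v_j\rangle_{B_1}$. As $v_j(0)=0$, the mean value formula reads

$$p_j=\int_{B_1}\Gamma\,\Delta v_j\,dx,$$

where $\Gamma$ is radial and $0\le\Gamma\le C|x|^{1-d}$. We split the integral into dyadic annuli and use (4.3). This gives the absolutely convergent representation

$$p_j=\sum_{n\ge0}\kappa_{j,n}\int_{B_1}\Gamma_n\,\Delta v_{j+n}\,dx\qquad\text{with }0\le\Gamma_n\le C .$$

Since the weights are nonnegative, (4.5) implies $p_j\cdot p_i\le C2^{-\nu(j-i)}$ for $j>i$. Lemma 4.1 yields

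$$\#\{j:|p_j|\ge\delta\}\le C\log(2/\delta)\qquad\text{for }0<\delta\le1. \tag{4.7}$$

*Step 4: Summability over all scales.* We next show

$$\sum_{j\ge0}Y_j\le C. \tag{4.8}$$

By the identity $|t|=2t_+-t$, the estimate (4.5) has the two-sided version

$$\int_{B_1}\int_{B_1}|\Delta v_j(x)\cdot v_i(y)|\,dx\,dy\le C2^{-\nu(j-i)}+C|p_i|\qquad\text{for }j>i. \tag{4.9}$$

Let $Z_j:=\|\Delta v_j\|_{H^{-1}(B_1)}\le C$, and suppose that $Z_j\ge\delta$ for some $\delta\in(0,1]$. Then there is a scalar function $\phi\in H^1_0(B_1)$ of norm one with $|\int\phi\,\Delta v_j\,dx|\ge c\delta$.

For small $t>0$, we contract the support of $\phi$ by the factor $1-2t$ and mollify at scale $t$. This changes $\phi$ by at most $Ct$ in $L^2$, and the result has $C^2$-norm at most $Ct^{-d}$. Choosing $t$ as a small multiple of $\delta$ and using (4.2), we find $\phi_j\in C_c^\infty(B_1)$ with $\|\phi_j\|_{C^2}\le1$ such that

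$$z_j:=\int\phi_j\,\Delta v_j\,dx=\int\Delta\phi_j\;v_j\,dx\qquad\text{satisfies}\qquad|z_j|\ge\delta':=c\,\delta^{d+1}.$$

For two such indices $j>i$, we use the first expression for $z_j$ and the second one for $z_i$. Then (4.9) gives

$$z_i\cdot z_j\le C_12^{-\nu(j-i)}+C_1|p_i|.$$

By (4.7), at most $C\log(2/\delta)$ indices satisfy $C_1|p_i|>(\delta')^2/4$. Lemma 4.1 applies to all the others. Hence

$$\#\{j:Z_j\ge\delta\}\le C\log(2/\delta),$$

and integration in $\delta$ gives $\sum_jZ_j\le C$.

Now write $v_j=h+w$, where $h$ is harmonic and $w\in H^1_0(B_1;\mathbb R^N)$ satisfies $\|Dw\|_{L^2}\le CZ_j$. The interior estimates for $h$ and the lower bound in (4.3) imply

$$O_{j+n}\le C2^{-n/2}O_j+C2^{n(d+1)/2}Z_j\qquad\text{for }n\ge1.$$

We fix $n$ such that the first coefficient is at most $\frac12$. Summation over $j$ gives $\sum_jO_j\le C$, and (4.8) follows from (4.4).

*Step 5: The limiting weight.* For $n\ge1$, let $\zeta=\eta-\eta_{r_n}$. Regarding $\eta_{r_n}$ as a function of the radius, we define

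$$\psi_n(x):=\int_{|x|}^\infty t^{1-d}\,\frac{d}{dt}\big(1-\eta_{r_n}(t)\big)^2\,dt,\qquad W:=\zeta^2W_{1/2}+\psi_nI .$$

The function $\psi_n\in C_c^\infty(B_{r_n})$ is nonnegative and satisfies

$$\psi_n\ge r_n^{1-d}\ \text{ on }B_{r_{n+1}},\qquad\psi_n+r_n|D\psi_n|\le Cr_n^{1-d}.$$

By (3.2), the gradient of $\psi_n$ cancels the contribution of the inner cutoff to $\operatorname{div}W$. Thus

$$\operatorname{div}W=|x|^{1-d}(\eta^2)'\,\omega ,$$

which is the gradient of a fixed function in $C_c^\infty(B_1)$. By (3.5) and (3.7), the right-hand side of (3.1) is bounded independently of $n$. Since $W_{1/2}\ge0$, we obtain

$$\int\psi_n\,d\operatorname{tr}S+\int\psi_n|\Delta v|^2dx\le C-\int\zeta^2\Delta v\cdot(W_{1/2}:D^2v)\,dx+\int|g||W||D^2v|\,dx. \tag{4.10}$$

As $|W|\le C\max\{|x|,r_n\}^{1-d}$, the last integral is at most $C\sum_{j\le n}2^{-\nu j}M_j$ by (4.2).

We compare the other integral on the right-hand side with the form in Lemma 3.2(b) for $w=\zeta v$. The difference $D^2w-\zeta D^2v$ involves only $v$ and $Dv$, and it is supported in the annuli $B_{r_j}\setminus B_{r_{j+1}}$ with $j\in\{0,n\}$. Therefore

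$$-\int\zeta^2\Delta v\cdot(W_{1/2}:D^2v)\,dx\le C(Y_0M_0+Y_nM_n)+\frac34\int|x|^{-d-1}|Dw|^2dx\le C\sum_{j=0}^nY_jM_j,$$

where we used $Y_j\le C$.

By (3.6), replacing $|\Delta v|^2$ with $|D^2v|^2$ on the left-hand side of (4.10) costs at most $CY_nM_n$. Altogether,

$$r_{n+1}^{1-d}\,m(B_{r_{n+1}})\le C+\sum_{j=0}^n\epsilon_jM_j,\qquad\epsilon_j:=C(Y_j+2^{-\nu j}).$$

The right-hand side is nondecreasing in $n$, and so is $r_n^{2\gamma-1}\ge1$. Moreover, $M_0,M_1\le C$ by (3.7). Hence the numbers $\widetilde M_j=r_j^{1-2\gamma}M_j$ satisfy

$$\widetilde M_{n+1}\le C+\sum_{j=0}^n\epsilon_j\widetilde M_j .$$

By (4.8), $\sum_j\epsilon_j\le C$. The discrete Gronwall lemma now gives (4.1), which completes the proof. ∎

## 5 A solution with no further regularity

**Proof of Theorem 2.4.** We construct the curve $U$ first and the potential afterwards.

*Step 1: The curve.* For $k\ge2$, let $I_k=[2^{-k},2^{-k}+16^{-k}]$. Define $\theta$ by $\theta(0)=0$ and

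$$\theta'=4^k/k\ \text{ on }I_k,\qquad\theta'=-1\ \text{ elsewhere}.$$

Since $\int_{I_k}\theta'^2=k^{-2}$, we have $\theta\in H^1_{\rm loc}(\mathbb R)$. Define $\sigma$ by

$$\sigma''=3(1+\theta'^2),\qquad\sigma(0)=1,\qquad\sigma'(0)=0 .$$

Choose an open interval $J\ni0$ of length at most $1$ on which $1\le\sigma\le2$, $|\sigma'|\le1$ and $|\theta|\le1$. Let $U\in H^2(J;\mathbb R^2)$ be a primitive of $\sigma(\cos\theta,\sin\theta)$.

Across $I_k$, the angle $\theta$ increases by $4^{-k}/k=|I_k|^{1/2}/k$. Hence $U'$ is not $\gamma$-Hölder continuous near $0$ for any $\gamma>\frac12$. By the Sobolev embedding, $U''\notin L^q$ near $0$ for any $q>2$.

*Step 2: A one-sided estimate.* Let $J_0$ be the set $J$ without $0$ and without the endpoints of the $I_k$. For $x\in J_0$ and $t\in J$, put

$$\Theta:=\theta(t)-\theta(x),\qquad F:=\Big|\int_x^t(1+\theta'^2)\Big| .$$

We claim that

$$\operatorname{sgn}(t-x)\,\theta'(x)\,\Theta\le F. \tag{5.1}$$

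If $\theta'(x)=-1$, this follows from $|\Theta|\le F$.

Let now $x\in I_k$. The increase of $\theta$ across any interval $I_l$ is smaller than the length of either adjacent gap. Hence $\theta\le\theta(\max I_k)$ to the right of $I_k$, and $\theta\ge\theta(\min I_k)$ to the left of it. The left-hand side of (5.1) is therefore at most the integral of $\theta'^2$ over the part of $I_k$ between $x$ and $t$. This proves (5.1).

Since $|\Theta|<\pi$, the bound (5.1) remains true with $\sin\Theta$ in place of $\Theta$. Furthermore, $1-\cos\Theta\le\Theta^2\le F$ by the Cauchy–Schwarz inequality. It follows that

$$\operatorname{sgn}(t-x)\big[\sigma'(t)-\sigma'(x)\cos\Theta-\sigma(x)\theta'(x)\sin\Theta\big]\ge3F-F-2F=0. \tag{5.2}$$

*Step 3: The potential.* For $x\in J_0$ and $y\in J$, the estimate (5.2) gives

$$\tfrac12\sigma(y)^2-\tfrac12\sigma(x)^2-U''(x)\cdot\big(U(y)-U(x)\big)=\int_x^y\sigma(t)\big[\sigma'(t)-\sigma'(x)\cos\Theta-\sigma(x)\theta'(x)\sin\Theta\big]dt\ge0 .$$

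We define

$$\Phi(z):=\sup_{x\in J_0}\Big[\tfrac12\sigma(x)^2+U''(x)\cdot\big(z-U(x)\big)\Big].$$

This function is convex and lower semicontinuous. For $y\in J_0$ and $z=U(y)$, the preceding inequality shows that the supremum is attained at $x=y$. Thus $\Phi$ is proper, and $U''(y)\in\partial\Phi(U(y))$ for all $y\in J_0$. ∎

## 6 Minimizers, the Neumann problem and phase-field systems

**Proof of Corollary 2.5.** (a) Let $\Phi_\lambda$, $0<\lambda\le1$, be the Moreau envelopes of $\Phi$. They are convex, have Lipschitz gradients, share an affine lower bound, and increase to $\Phi$ as $\lambda\downarrow0$. Let $u_\lambda$ minimize the corresponding energy $E_\lambda$ on $u+H^1_0$. Then $u_\lambda$ is a solution in the sense of Definition 2.1 with $A=\nabla\Phi_\lambda$, and $E_\lambda(u_\lambda)\le E(u)$.

By lower semicontinuity and monotone convergence, every weak $H^1$-limit point of $(u_\lambda)$ minimizes $E$. By strict convexity, it equals $u$. The energies converge as well, and therefore $\|Du_\lambda\|_{L^2}\to\|Du\|_{L^2}$. The estimate (2.2) for $u_\lambda$ is uniform in $\lambda$ and passes to the limit.

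(b) Near a boundary point we use normal coordinates, which are of class $C^2$ and in which $x_d$ is the distance to $\partial\Omega$. The Laplacian becomes an operator as in (A3) with $a_{id}=\delta_{id}$, and $\partial_du=0$ on $\{x_d=0\}$.

We extend $u,\xi,f,a$ and $b_1,\dots,b_{d-1}$ evenly, and $b_d$ oddly. The extension of $u$ belongs to $H^2$ and solves (2.1) in a full neighborhood, with the same graph $A$. Theorem 2.2 and a finite covering of $\overline\Omega$ prove the claim. ∎

**Proof of Corollary 2.6.** Let $\Lambda$ be a Lipschitz constant of $G$, and put $u^h=(u(\cdot+h)-u)/h$, where the shift acts on time.

(a) By (A2), we have $u^h\cdot(\partial_tu^h-\Delta u^h)\le\Lambda|u^h|^2$. Hence $|u^h|$ is a weak subsolution of $\partial_tw-\Delta w=\Lambda w$ with the Neumann condition. Its norm in $L^2(0,t_0/2;L^2)$ is bounded uniformly for small $h$. The $L^2$–$L^\infty$ estimate for the Neumann heat semigroup thus shows that $\partial_tu$ is bounded on $(t_0,T)\times\Omega$.

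For a fixed $z$ in the domain of $A$, the function $w=1+|u-z|$ likewise satisfies $\partial_tw-\Delta w\le Cw$. So $u$ is bounded on $(t_0,T)\times\Omega$ too. Since $u\in C([0,T];H^1)$, we can apply Corollary 2.5(b) at almost every time with $f=G(u)-\partial_tu$ and $q=\infty$.

(b) We bound $D\mu$ by difference quotients in time; see [10] for this technique in the scalar anisotropic case. The function $u^h$ has mean zero. Let $\|w\|_{-1}=\|D(-\Delta)^{-1}w\|_{L^2}$, where $\Delta$ is the Neumann Laplacian. By (A2) and interpolation,

$$\frac12\frac{d}{dt}\|u^h\|_{-1}^2+\|Du^h\|_{L^2}^2\le\Lambda\|u^h\|_{L^2}^2\le\|Du^h\|_{L^2}^2+C\|u^h\|_{-1}^2 .$$

We apply Gronwall's lemma, average over initial times in $(0,t_0/2)$, and let $h\to0$. This shows that $\|D\mu(t)\|_{L^2}=\|\partial_tu(t)\|_{-1}$ is essentially bounded on $(t_0,T)$.

Consequently, $f=\mu-\langle\mu\rangle_\Omega+G(u)$ belongs to $L^\infty(t_0,T;L^q)$, with $q=6$ if $d=3$ and with any finite $q$ if $d=2$. At almost every time, $u(t)$ solves (2.1) with $L=\Delta$, this right-hand side, and the monotone graph $A-\langle\mu(t)\rangle_\Omega$. The constant in Corollary 2.5(b) does not depend on the graph, and the assertion follows. ∎

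## References

[1] J. M. Ball and A. Majumdar. Nematic liquid crystals: from Maier–Saupe to a continuum theory. *Mol. Cryst. Liq. Cryst.*, 525:1–11, 2010.

[2] V. Barbu. A class of boundary problems for second order abstract differential equations. *J. Fac. Sci. Univ. Tokyo Sect. IA Math.*, 19:295–319, 1972.

[3] H. Brezis. Équations d'évolution du second ordre associées à des opérateurs monotones. *Israel J. Math.*, 12:51–60, 1972.

[4] H. Brezis and G. Stampacchia. Sur la régularité de la solution d'inéquations elliptiques. *Bull. Soc. Math. France*, 96:153–180, 1968.

[5] H. Brezis and W. A. Strauss. Semi-linear second-order elliptic equations in $L^1$. *J. Math. Soc. Japan*, 25:565–590, 1973.

[6] H. O. Cordes. Über die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen. *Math. Ann.*, 131:278–312, 1956.

[7] C. M. Elliott and S. Luckhaus. A generalised diffusion equation for phase separation of a multi-component mixture with interfacial free energy. IMA Preprint 887, 1991.

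[8] L. C. Evans, O. Kneuss, and H. Tran. Partial regularity for minimizers of singular energy functionals, with application to liquid crystal models. *Trans. Amer. Math. Soc.*, 368:3389–3413, 2016.

[9] M. Fuchs. *Topics in the Calculus of Variations*. Vieweg, Braunschweig, 1994.

[10] H. Garcke, P. Knopf, and J. Wittmann. The anisotropic Cahn–Hilliard equation: regularity theory and strict separation properties. *Discrete Contin. Dyn. Syst. Ser. S*, 16:3622–3660, 2023.

[11] É. Pardoux and A. Răşcanu. Backward stochastic differential equations with subdifferential operator and related variational inequalities. *Stochastic Process. Appl.*, 76:191–215, 1998.

[12] D. Serre. Divergence-free positive symmetric tensors and fluid dynamics. *Ann. Inst. H. Poincaré C Anal. Non Linéaire*, 35:1209–1234, 2018.
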